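\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ent}{\operatorname{Ent}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\title{Small Seshadri constants of Jacobians and ramified covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Seshadri constants measure the positivity of a line bundle near a point.
A single curve bounds them from above, while a lower bound has to control all
curves at once, and few values are known. Jacobians are a basic test case.
Let $C$ be a smooth complex projective curve of genus $g\ge2$, and let
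$(J,\theta)$ be its polarized Jacobian. The Seshadri constant of $J$ is
$$\eps=\eps(J)=\inf_{\Gamma}\frac{\theta\cdot\Gamma}{\operatorname{mult}_0\Gamma},$$
where $\Gamma$ runs over the irreducible curves in $J$ through the origin.
We compare it with two integers. One is the gonality $\gon(C)$. The other is
the least degree $\nu=\nu(C)\ge2$ of a map from $C$ onto a smooth curve of any
genus. We have $\nu\le\gon(C)\le g$, and $\nu=\gon(C)$ when $J$ is simple.

Our aim is to decide which curves of large genus have a small Seshadri
constant. This is the part concerning Jacobians of the problem of understanding
the stratification of $\mathcal A_g$ by $\eps$ (see \cite[\S7]{Gru}).
Nakamaye \cite{Nak} proved that $\eps\ge1$. Lazarsfeld \cite{Laz} proved that
$\eps\le\sqrt g$ and, extending the hyperelliptic case \cite{Ste}, that
\begin{equation}\label{laz}
\eps\le\frac{gn}{g+n-1}
\end{equation}
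when $C$ is an $n$-sheeted cover of $\PP^1$. His computation applies to a cover
of any curve: if it has degree $n$ and its ramification divisor has degree
$R>0$, then
\begin{equation}\label{cov}
\eps\le1+\frac{(2g-2)(n-1)}{R}.
\end{equation}
In particular there are double covers with $\eps\le3$ and arbitrarily large
gonality. Much less is known in the other direction. Genus three is treated in
\cite{B-Sz}. By work of Kong \cite{Kon} and Debarre \cite{Deb}, equality holds
in \eqref{laz} for hyperelliptic curves, and $\eps\ge2$ for the other curves of
genus at least four. Chan \cite{Cha} recognized double covers of curves of small
genus from a related invariant, the ample cone of the second symmetric product.
Larger lower bounds come from lengths of periods \cite{Laz}. Combined with
\cite{B-S}, they give $\eps\ge c\log g$ for a very general curve, but they do
not say which curves are the exceptions. To our knowledge, no converse to
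\eqref{laz} or \eqref{cov} was known for $\eps>2$.

Our approach is through correspondences. A curve in $J$ with a small Seshadri
ratio produces a curve $T\subset C\times C$ whose number of fixed points is
proportional to $g$. Now when two moving points $p,q$ of $C$ come together, so
do the divisors $A(p),A(q)$ for every correspondence $A$. Hence the fixed points
of $T$ force more and more coincidences among the iterates of $T$. The Hodge
index theorem leaves no room for these unless $T$ generates a finite equivalence
relation. In this way we show that \eqref{cov} is the only cause of a bounded
Seshadri constant.

\begin{theorem}\label{main}
Suppose that $g\ge(36\eps)^{50\eps}$. Then there is a map $f\colon C\to C'$
onto a smooth curve whose degree $n$ and ramification degree $R$ satisfy
$$2\le n\le e^{300\eps},\qquad R\ge\frac{g-1}{6\eps}.$$
\end{theorem}

Thus, along a sequence of curves with $g\to\infty$, the Seshadri constants are
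bounded if and only if all but finitely many of the curves are covers of
bounded degree with $R/g$ bounded away from zero. Since $\nu\le g$, it also
follows that there is an absolute constant $c>0$ such that \emph{every} curve
with $\nu\ge3$ satisfies
\begin{equation}\label{log}
\eps\ge c\,\frac{\log\nu}{\log\log\nu}.
\end{equation}
For simple Jacobians we obtain the exact value.

\begin{theorem}\label{simple}
For every real number $M$ there is an integer $g_0(M)$ with the following
property. If $J$ is simple, $g\ge g_0(M)$ and $\eps\le M$, then $n=\gon(C)$ is
at most $e^{300M}$, and
$$\eps=\frac{gn}{g+n-1}.$$
\end{theorem}

We have not optimized the constants. The exponential bound on $n$ in
Theorem~\ref{main} has the right order: for every $b\ge2$ there are curves of
arbitrarily large genus with $\nu=3^b$ and $\eps\le2b+1$. We do not know
whether the factor $\log\log\nu$ in \eqref{log}, which comes from the
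hypothesis on the genus, can be removed.

Section 2 contains the proofs of the two theorems and the examples. The proofs
use a construction of divisors of class $2\theta$ with a point of high
multiplicity, a description of the correspondences with many fixed points, and
a property of gonal maps when $J$ is simple. These are established in
Section 3.

\section{Proof of Theorems \ref{main} and \ref{simple}}

We begin with notation. Let $B$ be a smooth connected projective curve. For a
nonconstant map $z\colon B\to J$, put
$$\theta(z)=\deg z^*\theta,\qquad \mu(z)=\operatorname{length}z^{-1}(0).$$
If $\mu(z)>0$, then $\theta(z)/\mu(z)$ is the Seshadri ratio of the curve
$z(B)$. We may therefore replace $B$ by a finite cover at any time.

For a map $x\colon B\to C$, possibly constant, let $X_x\subset B\times C$ be its
graph and let $h(x)$ be its degree. For $x\ne y$ put
$$i(x,y)=X_x\cdot X_y=\deg\,(x,y)^*\Delta\ge0,$$
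where $\Delta\subset C\times C$ is the diagonal. Adjunction and the Hodge index
theorem give, for real coefficients $t_x$,
\begin{equation}\label{hodge}
X_x^2=-(2g-2)h(x),\qquad
\Big(\sum t_xX_x\Big)^2\le2\Big(\sum t_x\Big)\Big(\sum t_xh(x)\Big).
\end{equation}
These are the relations behind Mumford's gap principle \cite{Mum}. If the $t_x$
are integers with sum zero, then $X=\sum t_xX_x$ defines a map
$z\colon B\to J$, and
\begin{equation}\label{height}
\theta(z)=-\tfrac12X^2.
\end{equation}

By a \emph{correspondence} we mean a reduced curve $T\subset C\times C$ which
contains no fiber of either projection. Its degrees over the two factors are
denoted $d_1,d_2$. Suppose that $T\not\supset\Delta$ and $T\cdot\Delta>0$. On
the normalization of each component of $T$, the map $z=\OO(x-y)$ has
$\theta(z)=(g-1)(h(x)+h(y))+i(x,y)$ and $\mu(z)\ge i(x,y)$. Summing over the
components, we get as in \cite{Laz}
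\begin{equation}\label{upper}
\eps\le1+\frac{(g-1)(d_1+d_2)}{T\cdot\Delta}.
\end{equation}
For a cover $f\colon C\to C'$ of degree $n$, the correspondence
$C\times_{C'}C-\Delta$ has $d_1=d_2=n-1$, and its intersection number with
$\Delta$ is $R$. This gives \eqref{cov} and \eqref{laz}.

We call $f$ \emph{primitive} if it is not a composite of two maps of degree at
least $2$. If $f\colon C\to\PP^1$ is primitive of degree $n$ and
$g>(n-1)(N-1)$, then every nonconstant rational function of degree at most $N$
on $C$ is a rational function of $f$. This is the Castelnuovo--Severi
inequality. Finally, $W_k-W_k\subset J$ denotes the set of differences of two
effective divisors of degree $k$.

\begin{lemma}\label{collide}
Let $P,Q\subset B\times C$ be sums of graphs which coincide over a finite
subscheme $Z\subset B$. After their common components are cancelled, they still
coincide over $Z$, and $P\cdot X_y\ge\operatorname{length}Z$ for each remaining
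component $X_y$ of $Q$.
\end{lemma}

\begin{proof}
A graph restricts to a Cartier divisor on $Z\times C$, so it can be cancelled
there. The scheme $X_y\cap P$ then contains $X_y\cap(Z\times C)\cong Z$.
\end{proof}

\begin{lemma}\label{corr}
If $\gon(C)>30\eps^2$, then there is an irreducible correspondence
$T\ne\Delta$ with
$$T\cdot\Delta\ge\frac{2g-2}{12\eps}\max(d_1,d_2).$$
\end{lemma}

\begin{proof}
Put $a=12\eps$, $j=\lfloor2\eps\rfloor+1$ and $k=3(j-1)\le a/2$. Since
$\eps\ge1$, we have $k(2j-1)\le30\eps^2<\gon(C)$ and $a\le2g-2$. Choose an
irreducible curve $\Gamma\subset J$ through $0$ with Seshadri ratio less than
$j/2$. It lies on every effective divisor of class $2\theta$ that has
multiplicity at least $j$ at $0$. By Lemma~\ref{theta} below,
$\Gamma\subset W_k-W_k$. So $\Gamma$ is the image of a map $z\colon B\to J$
defined by $P-Q$, where
$$P=X_{p_1}+\dots+X_{p_l},\qquad Q=X_{q_1}+\dots+X_{q_l},\qquad1\le l\le k,$$
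and $P,Q$ have no common component. Since $l<\gon(C)$, the Abel map embeds the
$l$-th symmetric product of $C$ in $\Pic^l(C)$. Hence $P$ and $Q$ coincide over
$z^{-1}(0)$, and Lemma~\ref{collide} gives $P\cdot Q\ge l\mu(z)$.

Suppose that the lemma is false. Then
$$X_x\cdot X_y\le\frac{2g-2}{a}\big(h(x)+h(y)\big)$$
for distinct nonconstant maps $x,y\colon B\to C$. The same holds if one of them
is constant, because $a\le2g-2$, and it is trivial for $x=y$. Put
$\eta=(2g-2)\sum_\alpha(h(p_\alpha)+h(q_\alpha))$. Then
$$P\cdot Q\le\frac{l\eta}{a},\qquad P^2+Q^2\le-\eta+\frac{2(l-1)\eta}{a}.$$
The first inequality gives $\eta\ge a\mu(z)$. As $2(l-1)\le a$, it follows from
\eqref{height} that
$$2\theta(z)\ge\Big(1-\frac{2(l-1)}a\Big)\eta+2l\mu(z)\ge(a+2)\mu(z).$$
So the ratio of $\Gamma$ is at least $6\eps+1>j/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\gon(C)\le30\eps^2$, take for $f$ a map to $\PP^1$ of least degree; it has
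$R>2g-2$. Otherwise let $T$ be given by Lemma~\ref{corr}, and put $a=12\eps$.
Then $g\ge(36\eps)^{50\eps}\ge(3a)^{4a+2}$. By Lemma~\ref{core} below, $T$ is a
component of $C\times_{C'}C$ for a cover $f\colon C\to C'$ of degree at most
$e^{24a}\le e^{300\eps}$. The degree is at least $2$ because $T\ne\Delta$, and
$R\ge T\cdot\Delta\ge(g-1)/6\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Since $J$ is simple, every map of degree at least $2$ from $C$ onto a curve has
a rational target. So $n\le e^{300M}$ for large $g$ by Theorem~\ref{main}, and a
map $f\colon C\to\PP^1$ of degree $n$ is primitive. From now on $g$ is large in
terms of $n$, and the constants in $O(\cdot)$ depend only on $n$. We have
$R=2(g+n-1)$. By \eqref{laz}, it suffices to prove that every nonconstant
$z\colon B\to J$ with $\theta(z)<n\mu(z)$ satisfies
$\theta(z)\ge(2gn/R)\,\mu(z)$.

Put $H=f^*\OO(1)$, and let $A$ be an effective divisor of degree $g-1-n(n-1)$.
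By Riemann's singularity theorem, the theta divisor
$\{\alpha: h^0(\alpha\otimes H^{n-1}(A))>0\}$ has multiplicity at least $n$ at
$0$. Hence it contains $z(B)$. If $\alpha\otimes H^{n-1}$ has no section, then
neither has $\alpha\otimes H^{n-1}(A)$ for general $A$. Therefore
$z(b)\otimes H^{n-1}$ is effective for all $b\in B$. After a base change we can
write
$$z=\OO(D)\otimes H^{-r},\qquad D=\sum t_xX_x,\quad t_x\ge0,\quad
\sum t_x=rn,\quad r\le n-1.$$
Group the maps $x$ according to $u=f\circ x$. We may assume that each
nonconstant $u$ which occurs has all its $n$ lifts to $C$ defined on $B$. Let
$t_u\in\mathbb Z^n$ be the vector of their coefficients and $\bar t_u$ its mean.
If the entries of $t_u$ are all equal, we delete these terms from $D$ and lower
$r$. Let $U$ be the set of remaining nonconstant $u$. It is not empty, because
$z$ is not constant. For $u\in U$ put
$$h_u=\frac{\deg u}{n},\qquad Y_u=\sum_{f\circ x=u}(t_x-\bar t_u)X_x,$$
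and put $h=\max h_u$.

The divisor $D-\sum Y_u$ is numerically a combination of fibers of the two
projections of $B\times C$, so $\theta(z)=-\frac12(\sum Y_u)^2$. By
Lemma~\ref{equal} below, two distinct lifts of $u$ have $i(x,y)=h_uR/(n-1)$.
Lifts of distinct maps $u,u'$ have $i(x,y)\le\deg u+\deg u'=O(h)$. Since
$2g-2+R/(n-1)=2gn/(n-1)$, we obtain
\begin{equation}\label{th}
\theta(z)=\frac{gn}{n-1}\sum_{u\in U}h_u\,|t_u-\bar t_u|^2+O(h),
\end{equation}
with no error term if $|U|=1$. A nonconstant integer vector has
$|t_u-\bar t_u|^2\ge(n-1)/n$, so $\theta(z)\ge gh+O(h)$.

Next we estimate $\mu(z)$. Write $f_*D=\sum d_u[u]$ on $B\times\PP^1$, where
$[u]$ is the graph of $u$, and constant maps are now included. By
Castelnuovo--Severi, $H^0(H^r)=f^*H^0(\OO(r))$. So over $Z=z^{-1}(0)$ we have
$D=f^*E$ for a relative divisor $E$ on $Z\times\PP^1$, and hence $f_*D=nE$ over
$Z$. There are two cases.

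\smallskip
(i) \emph{Some $d_u$ is not divisible by $n$.} As $\sum d_u=rn$, some
$u'\ne u$ also occurs. Let $b$ be a point at which $Z$ has length $\ell$. Choose
a coordinate $\xi$ on $\PP^1$ in which all the maps that occur are finite at
$b$. Then $F=\prod(\xi-u')^{d_{u'}}\in\OO_{B,b}[\xi]$ is congruent modulo
$\mathfrak m_b^\ell$ to $G^n$ for a monic polynomial $G$. For $\lambda>0$
consider the valuation
$$v_\lambda\Big(\sum c_j(\xi-u)^j\Big)=\min_j\,(\operatorname{ord}_bc_j+j\lambda).$$
Put $\lambda_0=\max_{u'\ne u}\operatorname{ord}_b(u-u')$. For
$\lambda>\lambda_0$, the function $v_\lambda(F)$ is linear in $\lambda$ with
slope $d_u$, and it is at most $rn\lambda$. If $\ell>rn\lambda_0$, then
$v_\lambda(F)=nv_\lambda(G)$ for $\lambda$ slightly larger than $\lambda_0$.
This is impossible, since $v_\lambda(G)$ has integral slopes. So
$\ell\le rn\lambda_0$, and summing over $b$ gives $\mu(z)=O(h)$. For large $g$
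this contradicts $\theta(z)<n\mu(z)$.

\smallskip
(ii) \emph{Every $d_u$ is divisible by $n$.} Write $f_*D=nE_0$. Monic $n$-th
roots of polynomials over a $\QQ$-algebra are unique, so $E=E_0$ and $D=f^*E_0$
over $Z$. Write $D-f^*E_0=P-Q$, where $P$ and $Q$ are sums of $l\le n^2$ graphs
with no common component. The part of $P-Q$ over $u\in U$ is $Y_u$, which now
has integer coefficients. Let $l_u\ge1$ be the sum of its positive
coefficients, and put
$$\Lambda=\frac R{n-1}\sum_{u\in U}l_uh_u,\qquad\text{so that }h=O(\Lambda/g).$$
We have $|t_u-\bar t_u|^2\ge2l_u$ and
$P\cdot Q=\frac R{n-1}\sum l_u^2h_u+O(h)$. By \eqref{th} and
Lemma~\ref{collide},
\begin{equation}\label{two}
\theta(z)\ge\frac{2gn}{R}\Lambda+O(h),\qquad
\mu(z)\le\frac{\max l_u}{l}\Lambda+O(h).
\end{equation}
If $l=l_u$ for some $u$, then $P-Q=Y_u$ and both error terms vanish, so
$\theta(z)\ge(2gn/R)\mu(z)$. Otherwise $\max l_u/l\le1-n^{-2}$, and the same
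inequality follows from \eqref{two} for large $g$.
\end{proof}

We end this section with the examples announced in the introduction. Fix
$b\ge2$ and put $n=3^b$. The wreath product $S_3\wr\mathbb Z/b$ acts primitively
on $\{1,2,3\}^b$ (see \cite[\S2.7]{D-M}). Let $f\colon C\to\PP^1$ be a cover
with this monodromy and with $2t+2$ general branch points, where $t$ is large.
For the branch cycles take the cyclic shift, its inverse, and $t$ pairs of equal
transpositions which act on the first coordinate and generate $S_3$. Each
transposition gives $n/3$ simple ramification points, so $g\to\infty$ with $t$
and $2g-2\le2tn/3$. The pairs of sheets that differ in exactly one coordinate
form a correspondence $T$ with $d_1=d_2=2b$ and $T\cdot\Delta\ge2tn/3$. By
\eqref{upper},
$$\eps\le2b+1.$$

We claim that $\nu=n$. Suppose that $f'\colon C\to C'$ has degree $m$ with
$2\le m<n$. For a general constant $c$, the norm $y$ of $f-c$ is a nonconstant
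function of degree at most $n$ on $C'$. By Castelnuovo--Severi,
$y\circ f'=\varphi\circ f$ for a rational function $\varphi$. Since $f$ is
primitive and $m<n$, the field $\CC(C)$ is generated by $\CC(C')$ and $f$. Hence
$\deg y=n$, $\deg\varphi=m$, and $C$ is the normalized fiber product of $y$ and
$\varphi$. So, away from the ramified fibers of $\varphi$, the branch locus of
$f$ is a union of full fibers of $\varphi$. Such branch loci depend on at most
$(2m+1)+(t+1)$ parameters. For $t>2n$ this is less than $2t+2$, which proves
the claim.

\section{Theta divisors and correspondences with many fixed points}

It remains to prove Lemmas \ref{theta}, \ref{core} and \ref{equal}. Their proofs
use only the notation and the elementary facts at the beginning of Section 2, up
to Lemma~\ref{collide}.

\subsection{Divisors of class $2\theta$ with a point of high multiplicity}

The bound $\eps\ge2$ of \cite{Kon, Deb} comes from divisors of class $2\theta$
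with a point of multiplicity four. We obtain higher multiplicities from theta
divisors of rank two bundles. The last step of the next proof is the standard
Petri-type argument, used for instance in \cite{Bea}.

\begin{lemma}\label{sub}
Let $\mathcal M$ be a vector bundle of rank $r$ on $C$ with
$H^0(\mathcal M\otimes N)\ne0$ for a general line bundle $N$ of degree $d_0$.
Then $\mathcal M$ has a nonzero subbundle of slope at least $g-d_0-r+1$.
\end{lemma}

\begin{proof}
Let $\mathcal M_N\subset\mathcal M$ be the saturation of the image of
$H^0(\mathcal M\otimes N)\otimes N^{-1}$, and let $\rho(d)$ be its rank for
general $N$ of degree $d\ge d_0$. Since $\mathcal M_N\subset\mathcal M_{N(p)}$,
the function $\rho$ is nondecreasing, with values in $[1,r]$. So
$\rho(d)=\rho(d+1)$ for some $d\le d_0+r-1$. For general $N$ of degree $d$ and
general points $p,q$ we then have
$\mathcal M_N=\mathcal M_{N(p)}=\mathcal M_{N(p-q)}$. After $g$ such steps we
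get $\mathcal M_N=\mathcal M_{N'}$ for a general pair $(N,N')$. Thus
$F=\mathcal M_N$ does not depend on the general $N$.

For general $N$, every section of $F\otimes N$ extends along every first order
deformation of $N$. By Serre duality, the multiplication
$$H^0(F\otimes N)\otimes H^0(K_C\otimes F^\vee\otimes N^{-1})\to H^0(K_C)$$
is zero. As $F\otimes N$ is generically generated by its sections, the second
factor vanishes. Hence
$\chi(F\otimes N)=h^0(F\otimes N)\ge\operatorname{rk}F$, and $F$ has slope at
least $g-d$.
\end{proof}

\begin{lemma}\label{theta}
Let $j\ge1$ and $k=3(j-1)$, and assume that $\gon(C)>k(2j-1)$. For every
$z\in J$ outside $W_k-W_k$, there is an effective divisor of numerical class
$2\theta$ which has multiplicity at least $j$ at $0$ and does not contain $z$.
\end{lemma}

\begin{proof}
Let $L$ be a general line bundle of degree $g-1+j$. Then $V=H^0(L)$ and
$U=H^0(L\otimes z^{-1})$ have dimension $j$. Let $\mathcal M$ be the kernel of
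the evaluation map
$$(V\otimes\OO)\oplus(U\otimes z)\to L.$$
We claim that $H^0(\mathcal M\otimes N)=0$ for general $N$ of degree $g-1+j$.

If not, Lemma~\ref{sub} gives a subbundle $F\subset\mathcal M$ of rank
$\rho\le2j-1$ with $\deg F\ge-k\rho>-\gon(C)$. Note that a subsheaf of degree
greater than $-\gon(C)$ in a trivial bundle has a constant subbundle as its
saturation, because the associated map to a Grassmannian has degree less than
$\gon(C)$. Now $F\cap(U\otimes z)$ has degree at least $\deg F$, since the
quotient of $F$ by it embeds in $V\otimes\OO$. So its saturation is
$U_0\otimes z$ for a subspace $U_0\subset U$. This lies in $\mathcal M$, which
forces $U_0=0$. In the same way $F\cap(V\otimes\OO)=0$. Thus $F$ embeds in both
summands, with saturations $V_1\otimes\OO$ and $U_1\otimes z$ of rank $\rho$.

Let $D$ be the divisor of the determinant of $F\to V_1\otimes\OO$. It has degree
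$-\deg F<\gon(C)$, so $h^0(z(D))\le1$. The composite
$V_1\otimes\OO(-D)\to F\to U_1\otimes z$ is an injective map whose matrix has
entries in $H^0(z(D))$. It is therefore a constant invertible matrix times one
rational section $s$ of $z$. If $D_\infty$ is the polar divisor of $s$, it
follows that $F$ embeds in $V_1\otimes\OO(-D_\infty)$. Hence
$\deg D_\infty\le k$ and $z\in W_k-W_k$. This contradiction proves the claim.

By the claim, for general $N$ of degree $g-1+j$ the multiplication map
$$\big(V\otimes H^0(N)\big)\oplus\big(U\otimes H^0(N\otimes z)\big)\to H^0(L\otimes N)$$
is injective, and all four spaces on the left have dimension $j$. Choose a
linear form on $H^0(L\otimes N)$ which vanishes on the first summand and is a
perfect pairing on the second. By Serre duality it defines an extension
$$0\to K_C\otimes L^{-1}\to E\to N\to0$$
with $\chi(E)=0$. The coboundary maps for $E$ and $E\otimes z$ are the two
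pairings just chosen, so $h^0(E)=j$ and $h^0(E\otimes z)=0$. The locus
$\{\alpha\in J:H^0(E\otimes\alpha)\ne0\}$ is then the support of a divisor of
class $2\theta$ \cite{Ray}, which misses $z$. Near $0$ its equation is the
determinant of a square matrix of corank $j$ at $0$, so its multiplicity there
is at least $j$.
\end{proof}

\subsection{Correspondences with many fixed points}

Let $\mathbb K$ be an algebraic closure of $\CC(C)$, and let $\Omega$ be the set
of nonconstant $\mathbb K$-points of $C$. Any finite set of them consists of
maps $B\to C$ from one curve $B$. Dividing by $[\CC(B):\CC(C)]$, we obtain
functions $h$ and $i$ on $\Omega$ which do not depend on $B$. The group
$\operatorname{Aut}(\mathbb K/\CC)$ acts transitively on $\Omega$, and each of
its elements multiplies $h$ and $i$ by one positive constant. The stabilizer
$G_p$ of a point $p$ therefore preserves $h$ and $i$. Generic orbits of
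correspondences are studied from a similar point of view in \cite{Kri, Bel}. In
their terminology, Lemma~\ref{core} says that $T$ has a core, or is finitary.

For a finite set $S\subset\Omega$ put
$$m(S)=\sum_{x\in S}h(x),\qquad e(S)=\sum_{x,y\in S,\ x\ne y}i(x,y),$$
where the second sum is over ordered pairs. By \eqref{hodge},
\begin{equation}\label{dens}
e(S)\le(2g-2+2|S|)\,m(S).
\end{equation}

A nonempty finite $G_p$-invariant set $S$ has the form $A(p)=\{x:(p,x)\in A\}$
for a unique correspondence $A$. The degrees of $A$ are $|S|$ and $m(S)/h(p)$,
and $e(S)=A^2h(p)+(2g-2)m(S)$. In particular $m(S)/h(p)$ and $e(S)/h(p)$ are
integers. For $q\in\Omega$ put $S_q=A(q)$. This is the image of $S$ under any
automorphism that takes $p$ to $q$. The correspondence $A$ defines a morphism
$\tau$ from $C$ to a symmetric product of $C$, and for $q\ne p$ the maps
$\tau\circ p$ and $\tau\circ q$ agree on the scheme $(p,q)^{-1}\Delta$. So
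Lemma~\ref{collide} gives
\begin{equation}\label{force}
\sum_{x\in S\setminus S_q}i(x,y)\ge i(p,q)\qquad\text{for every }y\in S_q\setminus S.
\end{equation}

\begin{lemma}\label{core}
Let $a\ge1$ and $g\ge(3a)^{4a+2}$. Let $T\ne\Delta$ be an irreducible
correspondence with
$$T\cdot\Delta\ge\frac{2g-2}{a}\max(d_1,d_2).$$
Then $T$ is a component of $C\times_{C'}C$ for a cover $f\colon C\to C'$ of
degree at most $e^{24a}$.
\end{lemma}

Playing the fixed points of iterates against positivity is the idea of the
Drinfeld--Vl\u adu\c t bound \cite{D-V}. The extremal set in Step 2 below is
modelled on Hamidoune's atoms \cite{Ham}, and Step 3 is a comparison of entropy
and energy of logarithmic Sobolev type (compare \cite{D-S}).

\begin{proof}
We may assume that $d_1\ge d_2$. Fix $p\in\Omega$, and put $Q=T(p)$ and
$d=d_1=|Q|$. Then $Q$ is one $G_p$-orbit, $p\notin Q$, and for $q\in Q$
$$h(q)\le h(p),\qquad i_0:=i(p,q)\ge\frac{2g-2}{a}\,h(p).$$
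Put $N=(3a)^{4a}$. The hypothesis gives $g-1\ge3a^2N$.

\smallskip
{\bf Step 1}: \emph{$d\le2a^2$.} Apply \eqref{hodge} to
$(d/a)X_p+\sum_{q\in Q}X_q$. Discarding the terms $i(q,q')\ge0$, we get
$(2g-2)(d^2/a^2-d)\le8d^2$. So $1/a^2-1/d\le4/(g-1)\le1/(2a^2)$.

\smallskip
{\bf Step 2}: \emph{$T$ lies in the fiber product of a cover of degree at most
$N$.} Call $S\subset\Omega$ \emph{admissible} if it is nonempty and
$G_p$-invariant, $|S|\le g-1$, and $h(x)\le h(p)$ for all $x\in S$. Put
$$\delta(S)=\frac{e(S)}{(2g-2)m(S)},\qquad\beta=\frac1{2a\log3a},\qquad
\Phi(S)=\delta(S)-\beta\log|S|.$$
By \eqref{dens}, admissible sets have $\delta(S)\le2$. Since $\beta\log N=2$,
those with $|S|>N$ have $\Phi(S)<0=\Phi(\{p\})$. On those with $|S|\le N$, the
function $\Phi$ takes finitely many values, by the integrality noted above. So
$\Phi$ attains its maximum at an admissible set $S$, and $|S|\le N$.

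The number $\gamma=|S_q\setminus S|$ is the same for all $q\in Q$. We show that
it is zero. Consider the $G_p$-invariant function
$F=\sum_{q\in Q}(\mathbf 1_S+\mathbf 1_{S_q})$ and its nonempty level sets
$L_j=\{F\ge j\}$, $j=1,2,\dots$. They are admissible, because $h(q)\le h(p)$ and
$|L_j|\le(d+1)|S|\le g-1$. We have $\sum_jm(L_j)=\sum_q(m(S)+m(S_q))$ and
$\delta(S_q)=\delta(S)$. Using \eqref{force}, we find
\begin{align*}
\sum_je(L_j)&=\sum_{x\ne y}i(x,y)\min(F(x),F(y))
\ \ge\ \sum_{q\in Q}\big(e(S\cup S_q)+e(S\cap S_q)\big)\\
&=\sum_{q\in Q}\Big(e(S)+e(S_q)+2\sum_{x\in S\setminus S_q,\ y\in S_q\setminus S}i(x,y)\Big)\\
&\ge(2g-2)\,\delta(S)\sum_jm(L_j)+2d\gamma\,i_0.
\end{align*}
On the other hand, $\delta(L_j)\le\delta(S)+\beta\log(|L_j|/|S|)$ by the choice
of $S$, and $m(L_j)\le h(p)|L_j|$. Therefore
\begin{equation}\label{gain}
\frac{2d\gamma}{a}\le\beta\sum_{|L_j|>|S|}|L_j|\log\frac{|L_j|}{|S|}.
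\end{equation}
For $1\le t\le d+1\le3a^2$ we have
$t\log t\le(t-1)(1+\log t)\le2(t-1)\log3a$. So the right side of \eqref{gain} is
at most
$$\frac1a\sum_j|L_j\setminus S|=\frac1a\sum_{x\notin S}F(x)=\frac{d\gamma}{a}.$$
Hence $\gamma=0$.

Thus $\tau\circ p=\tau\circ q$, where $\tau$ is the nonconstant morphism
attached to $S=A(p)$. Let $f\colon C\to C'$ be the induced map onto the
normalization of $\tau(C)$. Then $T\subset C\times_{C'}C$. The fiber
$\Sigma=\{x\in\Omega:f\circ x=f\circ p\}$ has $\deg f$ elements, and for a fixed
$s\in S$ each of them satisfies $(x,s)\in A$. So $\deg f\le m(S)/h(p)\le N$.

\smallskip
{\bf Step 3}: \emph{the degree can be lowered to $e^{24a}$.} The monodromy group
of $f$ acts transitively on $\Sigma$. It preserves $h$, $i$, and the directed
graph on $\Sigma$ defined by $T$. The connected components of this graph are
blocks of imprimitivity. Replacing $f$ by the corresponding factor, we may
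assume that the graph is connected, and hence strongly connected. Put
$n=|\Sigma|\le N$.

Consider the random walk on $\Sigma$ which stays at $x$ with probability $1/2$
and otherwise moves to a uniformly chosen point of $T(x)$. Its distribution
tends to the uniform one. For $u\colon\Sigma\to[0,\infty)$ put
$$\mathcal E(u)=\sum_{s\ne t}i(s,t)u(s)u(t),\qquad
\Ent(u)=-\sum_tu(t)^2\log u(t)^2.$$
Let $u_x$ be the square root of the distribution after $k$ steps from $x$. By
transitivity, $\mathcal E(u_x)$ and $\Ent(u_x)$ do not depend on $x$. Let $v$ be
the square root of the distribution after $k+1$ steps from $p$. We claim that
\begin{equation}\label{lsi}
\mathcal E(v)-\mathcal E(u_p)\ge\frac{i_0}{18}\big(\Ent(v)-\Ent(u_p)\big).
\end{equation}

For a family $(\phi_x)$ write
$\langle\phi\rangle=\frac12\phi_p+\frac1{2d}\sum_{q\in Q}\phi_q$, so that
$v^2=\langle u^2\rangle$. We work on the support of $v$, and put $r_x=u_x/v$ and
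$w_q=u_p-u_q$. Then $\langle r^2\rangle=1$ and $r_p\le\sqrt2$. Both sides of
\eqref{lsi} will be compared with
$$\Xi=\frac1d\sum_{q\in Q}\sum_tw_q(t)^2\big(5+r_q(t)\big).$$

For the left side we have
\begin{align*}
\mathcal E(v)-\mathcal E(u_p)
&=\frac12\sum_{s\ne t}i(s,t)\,v(s)v(t)\,\big\langle(r(s)-r(t))^2\big\rangle\\
&\ge\frac1{8d}\sum_{q\in Q}\sum_t\sum_{s\ne t}i(s,t)\,v(s)v(t)
\Big(\frac{w_q(s)}{v(s)}-\frac{w_q(t)}{v(t)}\Big)^2.
\end{align*}
Fix $q$ and $t$, and write $w=w_q$. Keeping only those $s$ with $w(s)w(t)<0$, we
see that the innermost sum is at least
\begin{equation}\label{inner}
2|w(t)|\sum_si(s,t)|w(s)|+\frac{w(t)^2}{v(t)}\sum_si(s,t)\,v(s).
\end{equation}
Suppose that $w(t)<0$. For $u_p(t)<\lambda\le u_q(t)$, apply \eqref{force} to
$S=\{u_p\ge\lambda\}$, for which $S_q=\{u_q\ge\lambda\}$. It says that the sum
of $i(s,t)$ over the points $s$ with $u_q(s)<\lambda\le u_p(s)$ is at least
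$i_0$. Integrating over $\lambda$, we find that the first sum in \eqref{inner}
is at least $i_0|w(t)|$. Taking $\lambda=u_q(t)$ and using $v\ge u_p/\sqrt2$, we
find that the second is at least $i_0u_q(t)/\sqrt2$. So \eqref{inner} is at
least $i_0w(t)^2(2+r_q(t)/\sqrt2)$. If $w(t)>0$, the first estimate with $p$ and
$q$ exchanged shows that \eqref{inner} is at least $2i_0w(t)^2$, and in this
case $r_q(t)\le\sqrt2$. In both cases \eqref{inner} is at least
$\frac3{10}i_0w(t)^2(5+r_q(t))$. Hence
$$\mathcal E(v)-\mathcal E(u_p)\ge\tfrac3{80}\,i_0\,\Xi.$$

For the right side, put $\psi(r)=r^2\log r^2-r^2+1$. Then
$\Ent(v)-\Ent(u_p)=\sum_tv(t)^2\langle\psi(r(t))\rangle$. Integrating the
inequality $|4r\log r|\le2|r^2-1|$ gives $\psi(r)\le\frac23(r-1)^2(r+2)$. From
$\langle r^2\rangle=1$ we get $\langle r\rangle\le1$ and, by the triangle
inequality, $(r_p-1)^2\le\langle(r-r_p)^2\rangle$. Therefore
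\begin{align*}
\big\langle(r-1)^2(r+2)\big\rangle
&\le2\big\langle(r-r_p)^2(r+2)\big\rangle+6(r_p-1)^2\\
&\le\frac1d\sum_{q\in Q}(r_q-r_p)^2(5+r_q).
\end{align*}
So $\Ent(v)-\Ent(u_p)\le\frac23\Xi$. Since $\frac9{160}>\frac1{18}$, this proves
\eqref{lsi}.

Now sum \eqref{lsi} over all $k\ge0$. At $k=0$ both $\mathcal E$ and $\Ent$
vanish. In the limit $\Ent=\log n$ and $\mathcal E=\sum_{t\ne p}i(p,t)=R\,h(p)$,
where $R$ is the ramification degree of $f$. We have
$R\le2g-2+2n\le\frac43(2g-2)$. Hence $\log n\le18R\,h(p)/i_0\le24a$.
\end{proof}

\subsection{Gonal maps of curves with simple Jacobian}

\begin{lemma}\label{equal}
Let $J$ be simple, and let $f\colon C\to\PP^1$ be primitive of degree $n$, with
ramification degree $R$. If $g$ is large in terms of $n$, then any two distinct
$x,y\in\Omega$ with $f\circ x=f\circ y$ satisfy $i(x,y)=h(x)R/(n-1)$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\Omega$ be a fiber of $f$, let $G$ be the monodromy group, and
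let $h$ be the common value of $h(x)$ on $\Sigma$. Let $W\subset\QQ^\Sigma$ be
the space of vectors with sum zero. Since $\sum_{y\ne x}i(x,y)=hR$ and
$R=2g-2+2n$, we have for $t\in W$
\begin{equation}\label{form}
-\Big(\sum t_xX_x\Big)^2=\frac12\sum_{x\ne y}i(x,y)(t_x-t_y)^2-2nh\sum t_x^2.
\end{equation}
The pairs with $i(x,y)\ge hR/(n-1)$ form a nonempty $G$-invariant graph, which
is connected because $G$ is primitive. So the first term on the right is at
least $c_nhR\sum t_x^2$ with $c_n>0$, and \eqref{form} is positive definite on
$W$ for large $g$.

The adjacency matrices of the components of $C\times_{\PP^1}C$ form a basis of
$\End_G(\QQ^\Sigma)$, and this algebra acts on $H^1(C,\QQ)$ by correspondences.
The matrix with all entries $1$ acts as $f^*f_*=0$, so the action factors
through $\End_G(W)$. This action is faithful. Indeed, if an invariant integer
matrix with rows in $W$ acts as zero, then the map $C\to J$ which it defines is
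constant, and its rows vanish by \eqref{height} and \eqref{form}. Thus
$\End_G(W)$ embeds in $\End(J)\otimes\QQ$ or its opposite, and so it is a
division algebra. Both $H^1(C,\QQ)$ and $W$ are free modules over it. Hence
their characters are proportional, with ratio $2g/(n-1)$.

Let $T\ne\Delta$ be the component of $C\times_{\PP^1}C$ containing $(x,y)$, of
degree $d$ over each factor. Its trace is $0$ on $\QQ^\Sigma$ and $d$ on the
constants, so it is $-d$ on $W$. The Lefschetz formula gives
$$T\cdot\Delta=2d+\frac{2gd}{n-1}=\frac{dR}{n-1},$$
and $i(x,y)/h(x)=(T\cdot\Delta)/d$.
\end{proof}

\end{document}
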